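\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bo}{\bar\omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Uniqueness at infinity for 2D Navier--Stokes]
{A logarithmic threshold at infinity for uniqueness of solutions to the 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

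\begin{abstract}
We determine how fast a solution to the unforced Navier--Stokes equations in the plane, with the canonical pressure, may grow at infinity before its initial velocity ceases to determine it. Uniqueness holds for velocities that are $O(\log^\alpha|x|)$ with $\alpha<1$, and for $\alpha=1$ if the gradient obeys the same bound. For every $\alpha>1$ we construct two different global $C^\infty$ solutions with the same initial velocity, whose velocities and gradients are $O(\log^\alpha|x|)$. They have finite energy and enstrophy with respect to every weight $(1+|x|)^{-\gamma}$, $\gamma>0$. The construction also applies to the Euler equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:Intro}

\noindent We study an incompressible fluid that fills the plane and is subject to no external force:
\begin{equation}\label{e:NS}
\left\{
\begin{array}{rl}
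\partial_t u+u\cdot\nabla u+\nabla p&=\nu\Delta u,\\
\dv u&=0,\\
u(0)&=u^0.
\end{array}\right.
\end{equation}
These are the Navier--Stokes equations if $\nu>0$ and the Euler equations if $\nu=0$. The vorticity is $\omega=\partial_1u^2-\partial_2u^1$.

If the velocity does not decay, \eqref{e:NS} needs a condition at infinity. Indeed, for any function $U_\infty(t)$ with $U_\infty(0)=0$, the change of frame
\begin{equation}\label{e:frame}
u(t,x)\longmapsto u\Big(t,x+\int_0^tU_\infty\Big)-U_\infty(t)
\end{equation}
gives another solution with the same initial velocity. Kelliher \cite{K} proved that for Euler flows with bounded velocity and vorticity this is the only freedom at infinity. In a suitable frame the pressure gradient is given by an explicit integral, \eqref{e:Pi} below, and the solution is the unique one constructed in \cite{Serfati,AKLL}. Bounded solutions to the Navier--Stokes equations behave in the same way \cite{Kato,KV}. We call a solution with this canonical pressure \emph{inertial}.

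Our purpose is to find how far this picture extends to solutions that grow. For the heat equation the answer is classical: uniqueness holds up to growth of order $e^{C|x|^2}$, and fails a little beyond \cite{Tych,Tack}. We show that for inertial solutions to the Navier--Stokes equations the corresponding threshold is $\log|x|$:
\[
\begin{array}{lll}
|u|\le C\log^\alpha(e+|x|),&\alpha<1:&\text{uniqueness},\\[2pt]
|u|+|\nabla u|\le C\log^\alpha(e+|x|),&\alpha=1:&\text{uniqueness},\\[2pt]
|u|+|\nabla u|\le C\log^\alpha(e+|x|),&\alpha>1:&\text{non-uniqueness}.
\end{array}
\]
In the last case the two solutions are smooth up to and including $t=0$. They are not related by \eqref{e:frame}, and no force or harmonic pressure drives them apart.

Here is a heuristic explanation of the threshold. An unstable vortex of unit size and speed $\lambda$ amplifies a disturbance by a factor $e^{\sigma\lambda t}$. If it has zero circulation, it produces no velocity at a distance so long as it is radial. Once it breaks up, however, it produces a strain of order $\lambda d^{-4}$ at distance $d$. Place vortices of speeds $\lambda_n=q^n$ at distances $d_n$ from the origin, where $\lambda_n=\log^\alpha d_n$. The breakup of vortex $n+1$ then causes that of vortex $n$, after a delay of order
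\[
\lambda_n^{-1}\log d_{n+1}\approx\lambda_n^{1/\alpha-1}.
\]
These delays are summable exactly when $\alpha>1$. In that case a chain of breakups can arrive from infinity in finite time.

Three things are needed to make this a proof. First, the signal sent by one vortex to the next is produced during the fully nonlinear stage of its breakup, and we must show that it does not vanish. We do so by expressing it as a Laplace transform and choosing $q$ outside a countable set. Second, with viscosity the vortices overlap at once, so there is no exact radial solution to compare against. We construct a substitute by adjusting the initial velocity with a fixed point argument. Third, to prove uniqueness we must show that no flow of speed $\lambda$ amplifies disturbances much faster than these vortices do. The usual energy estimate allows the rate $\lambda^2/\nu$, which would only reach $\alpha=1/2$. An entropy estimate lowers the rate to $\lambda$, up to logarithms.

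\bigskip

We turn to earlier work. Bounded solutions to the 2D Navier--Stokes equations are global \cite{GMS}; see \cite{Gallay} for a survey, and \cite{Cobb} for the conditions at infinity that select them. For unbounded data, global weak solutions are known to exist in weighted $L^2$ spaces \cite{Basson,FL}, the kind of space also used for homogeneous statistical solutions \cite{VF}. Our examples show that uniqueness fails in $L^2((1+|x|)^{-\gamma}dx)$ for every $\gamma>0$, even among smooth solutions. For $\gamma=0$, uniqueness is the classical theorem for finite energy solutions. For the Euler equations with \emph{bounded} vorticity, uniqueness persists for velocities growing almost like $|x|^{1/2}$ \cite{CK,CobbKoch}.

The proofs of non-uniqueness for the Navier--Stokes equations that we know of rely on a singularity at small scales, in the force \cite{ABC} or in the initial velocity \cite{CP,MNY}, or on low regularity of the solution. Unstable radial vortices were first used to prove non-uniqueness by Vishik \cite{Vishik}, for the forced Euler equations. Non-uniqueness for the unforced 2D Euler equations with unbounded vorticity has recently been announced in \cite{HQSZ1,HQSZ2,Choi,Coic}. Of these, the closest to our work is that of Hou, Qin, Song, and Zhang \cite{HQSZ1}, who use arrays of vortices of zero circulation to test the sharpness of Yudovich's uniqueness condition. Our main concern is the viscous case. The idea that an error can pass through infinitely many stages in finite time goes back to Lorenz \cite{Lorenz}.

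\bigskip

The plan of the paper is this. We state our results in Section \ref{S:Results} and fix notation in Section \ref{S:Background}. Uniqueness is proved in Section \ref{S:Uniqueness}. We study a single vortex in Section \ref{S:Vortex} and finite chains of vortices in Section \ref{S:Chain}, and pass to the limit in Section \ref{S:Limit}. Section \ref{S:Afterword} lists what we leave open. Appendix \ref{A:Lemmas} records some standard estimates.

\section{Statement of results}\label{S:Results}

\noindent Let $K(x)=x^\perp/(2\pi|x|^2)$ be the Biot--Savart kernel, and set
\[
\jb{x}=(1+|x|^2)^{1/2},\qquad \Theta_\alpha(x)=\log^\alpha(e+|x|).
\]
Fix $\vartheta\in C_c^\infty(\R^2)$ equal to $1$ near the origin. For a matrix field $F$ with $|F|\le C\jb{x}^{1/2}$ define, summing over repeated indices,
\begin{equation}\label{e:Pi}
\Pi(F)=(\vartheta K^\perp)*\partial_i\partial_jF^{ij}
+\partial_i\partial_j[(1-\vartheta)K^\perp]*F^{ij}.
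\end{equation}
This distribution does not depend on $\vartheta$. With $F=u\otimes u$, it is the pressure gradient of \cite{K} for $U_\infty\equiv0$.

\begin{definition}\label{D:Sol}
Let $\nu\ge0$. An \emph{inertial solution} on $[0,T]$ is a continuous divergence-free vector field $u$ on $[0,T]\times\R^2$, bounded by $C\Theta_\alpha$ for some $C$ and $\alpha$, that satisfies \eqref{e:NS} as distributions with $\nabla p=\Pi(u\otimes u)$.
\end{definition}

\begin{theorem}[Uniqueness]\label{T:Unique}
Let $u$ and $v$ be inertial solutions on $[0,T]$ with $u(0)=v(0)$. Then $u=v$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\nu>0$ and $|u|+|v|\le C\Theta_\alpha$ for some $\alpha<1$;
\item[(ii)] $\nu\ge0$ and $|u|+|v|+|\nabla u|+|\nabla v|\le C\Theta_1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{T:Nonunique}
Let $\nu\ge0$ and $\alpha>1$. There are two different inertial solutions, defined for all $t\ge0$, with the same initial velocity $u^0\in C^\infty(\R^2)$. For every $T>0$, each has the following properties on $[0,T]\times\R^2$:
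\begin{enumerate}
\item[(i)] all spatial derivatives of $u$ are continuous, and $|u|+|\omega|\le C\Theta_\alpha$;
\item[(ii)] $\sup_{t\le T}\int(|u|^2+|\nabla u|^2)\jb{x}^{-\gamma}\,dx<\infty$ for every $\gamma>0$;
\item[(iii)] if $\nu>0$ then $u\in C^\infty([0,T]\times\R^2)$ and $|\nabla u|\le C\Theta_\alpha$.
\end{enumerate}
\end{theorem}

\begin{cor}
For $\nu>0$, inertial solutions satisfying $|u|+|\nabla u|\le C\Theta_\alpha$ are determined by their initial velocity if and only if $\alpha\le1$.
\end{cor}

\begin{remark}
By (ii), the two solutions of Theorem \ref{T:Nonunique} cannot differ by a change of frame.
\end{remark}

\section{Background material}\label{S:Background}

\noindent We write $B_r(x)$ for a disk, and identify $\R^2$ with $\C$ when convenient. We will often use the inequalities
\begin{equation}\label{e:Theta}
\Theta_\alpha(y)\le C\Theta_\alpha(x)\jb{y-x}^{1/4},\qquad
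\Theta_\alpha(y)\le C(\Theta_\alpha(x)+|y-x|).
\end{equation}
If $F\in L^2$ has compact support then $\Pi(F)=\nabla R_iR_jF^{ij}$, where the $R_i$ are the Riesz transforms. For any $F$, away from its support, $\Pi(F)$ is the convolution of $F$ with a kernel bounded by $C|x|^{-3}$.

Perturbations of a vortex will be measured in the real Hilbert space $X$ with norm
\[
\norm{\zeta}=\norm{\jb{y}^4\zeta}_{L^2(\R^2)}.
\]
The \emph{quadrupole moment}, $Q(\zeta)=\int(y_1+iy_2)^2\zeta\,dy$, is bounded on $X$.

\begin{lemma}\label{L:BS}
We have $\norm{K*\zeta}_{L^\infty}\le C\norm{\zeta}_{L^1}^{1/2}\norm{\zeta}_{L^\infty}^{1/2}$ and $\norm{K*\zeta}_{H^1(B_1(z))}\le C\norm{\zeta}$. If $\int\zeta=0$ then $\norm{K*\zeta}_{L^2(B_1(z))}\le C\jb{z}^{-2}\norm{\zeta}$.
\end{lemma}
\begin{proof}
The first two bounds are standard. For the third, take $|z|\ge4$ and replace $K(x-y)$ by $K(x-y)-K(x)$. For $|y|\le|z|/2$ this is $O(|y||z|^{-2})$. On the remaining set, $\zeta$ has norm at most $C|z|^{-3}\norm{\zeta}$ in $L^1\cap L^2$.
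\end{proof}

\section{Uniqueness below the threshold}\label{S:Uniqueness}

\noindent Theorem \ref{T:Unique} follows at once from the next two propositions.

\begin{prop}\label{P:Energy}
Let $\nu\ge0$, and let $u,v$ be inertial solutions on $[0,T]$ with $u(0)=v(0)$. If $|u|+|v|\le C\Theta_1$ and $|\nabla u|+|\nabla v|\le Ct^{-1/2}\Theta_1$ then $u=v$.
\end{prop}
\begin{proof}
Let $w=u-v$ and $F=u\otimes u-v\otimes v$, so that $|F|\le C\Theta_1|w|$ and
\[
\partial_tw+v\cdot\nabla w+w\cdot\nabla u+\Pi(F)=\nu\Delta w.
\]
Let $\chi_z$ be the translate by $z$ of a cutoff equal to $1$ on $B_1(0)$ and supported in $B_2(0)$. Define the bounded function
\[
m(t)=\sup_z\,\jb{z}^{-1/2}\int\chi_z^2|w(t)|^2.
\]
Multiply the equation by $\chi_z^2w$ and integrate. (For $\nu>0$, the regularity needed is in Lemma \ref{L:Mild}.) Split $F$ into its parts inside and outside $B_4(z)$. For the inner part, integrate by parts and use that the Riesz transforms are bounded on $L^2$. This gives
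\begin{align*}
\frac d{dt}\int\chi_z^2|w|^2
&\le Ct^{-1/2}\Theta_1(z)\norm{w}_{L^2(B_4(z))}^2\\
&\qquad+C\norm{w}_{L^2(B_2(z))}\int\frac{\Theta_1(y)|w(y)|}{\jb{y-z}^3}\,dy.
\end{align*}
Now $\norm{w}_{L^2(B_1(y))}$ is bounded both by $\jb{y}^{1/4}m^{1/2}$ and by $C\Theta_1(y)$. By \eqref{e:Theta}, then,
\[
\jb{z}^{-1/2}\frac d{dt}\int\chi_z^2|w|^2
\le Ct^{-1/2}\min\{\Theta_1(z)m,\jb{z}^{-1/4}\}.
\]
Using the first bound when $\jb{z}\le m^{-4}$ and the second otherwise, we obtain
\[
m(t)\le C\int_0^ts^{-1/2}m(s)\log(e+1/m(s))\,ds.
\]
Osgood's lemma gives $m\equiv0$.
\end{proof}

\begin{prop}\label{P:Gradient}
Let $\nu>0$, and let $u$ be an inertial solution on $[0,T]$ with $|u|\le C\Theta_\alpha$. Then
\[
|\omega|\le Ct^{-1/2}\Theta_\alpha\log^{1/2}(e\Theta_\alpha),\qquad
|\nabla u|\le Ct^{-1/2}\Theta_\alpha\log^{3/2}(e\Theta_\alpha).
\]
\end{prop}
\begin{proof}
We compare the entropy of an adjoint solution with its second moment, an idea due to Nash \cite{Nash}. By Lemma \ref{L:Mild}, $|\nabla\omega|\le Ct^{-1}\Theta_\alpha^M$ for some $M\ge1$. Fix $(t,x)$, and put $U=\Theta_\alpha(x)$ and $\ell=\sqrt t\,(eU)^{-M}$. Let $g$ solve
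\[
-\partial_sg-u\cdot\nabla g=\nu\Delta g\ \text{ on }[t/2,t],\qquad
g(t,y)=(\pi\ell^2)^{-1}e^{-|y-x|^2/\ell^2}.
\]
Then $g(s)$ is a positive probability density. It decays faster than any power, by comparison with $e^{C(t-s)}\jb{y}^{-k}$. So do its derivatives, by interior estimates and Lemma \ref{L:Mild}. Hence $J=\int g(s)\omega(s)$ is independent of $s$, and $|\omega(t,x)-J|\le Ct^{-1/2}$ by the choice of $\ell$.

Let $V(s)=\int|y-x|^2g$. By \eqref{e:Theta}, $\int|u|^2g\le C(U^2+V)$, and so $|V'|\le C(U^2+V)$. It follows that $V\le CU^2t$ and $\int|u|^2g\le CU^2$. Gaussians minimize $\int g\log g$ for a given second moment, so $\int g\log g\ge-\log(\pi eV)$. Since $\dv u=0$,
\[
\nu\int_{t/2}^t\int\frac{|\nabla g|^2}{g}
\le\int g\log g\,\Big|_{s=t/2}^{s=t}
\le\log\frac{CU^2t}{\ell^2}\le C\log(eU).
\]
Choose $s$ at which the inner integral on the left is at most its average. Because $\omega$ is a curl,
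\[
|J|=\Big|\int u\cdot\nabla^\perp g\Big|
\le\Big(\int|u|^2g\Big)^{1/2}\Big(\int\frac{|\nabla g|^2}g\Big)^{1/2}
\le Ct^{-1/2}U\log^{1/2}(eU).
\]
This is the bound on $\omega$. The bound on $\nabla u$ follows from Lemma \ref{L:Log} with $\rho=\sqrt t$ and the same $\ell$.
\end{proof}

\section{An unstable vortex}\label{S:Vortex}

\noindent In this section we construct the vortex from which our chains are built. We show that it has just one unstable mode, that this mode survives rough perturbations of the equation, and that the vortex can break up in only one way.

\subsection{The spectrum}

Let $\bo\in C_c^\infty(\R^2)$ be radial, with velocity $\bar u=K*\bo=\Omega(r)y^\perp$. The linearized Euler operator is
\[
\LL\zeta=-\bar u\cdot\nabla\zeta-(K*\zeta)\cdot\nabla\bo.
\]
For $Q\in\C$, let $\Gamma_Q$ be the linear strain field whose complex conjugate is $\frac{3i}{2\pi}Qy$.

\begin{prop}\label{P:Spectrum}
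There is a radial $\bo\in C_c^\infty(B_2(0))$ with $\int\bo=0$ for which $\LL$ has an eigenfunction $\phi=g(r)e^{2i\theta}\in C_c^\infty(B_2(0))$ whose eigenvalue $\mu$ has real part $\sigma>0$. There is also a functional $a(\zeta)=\int\zeta\phi^*$, with $\phi^*=g^*(r)e^{-2i\theta}$ bounded and Lipschitz, such that, setting
\[
A(\zeta)=|a(\zeta)|,\qquad B(\zeta)=\norm{\zeta-\re(a(\zeta)\phi)},
\]
the following hold for all $p,Q\in\C$, $\zeta\in X$, and $t\ge0$:
\begin{enumerate}
\item[(i)] $a(\re(p\phi))=p$ and $a(e^{t\LL}\zeta)=e^{\mu t}a(\zeta)$;
\item[(ii)] $B(e^{t\LL}\zeta)\le C_\eps e^{\eps t}B(\zeta)$ for every $\eps>0$;
\item[(iii)] $Q(\re(p\phi))=c_1\bar p$ and $a(\Gamma_Q\cdot\nabla\bo)=c_2Q$, with $c_1,c_2\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
We smooth the vortex equal to $2$ for $r<1$, to $-1$ for $1<r<\sqrt3$, and to $0$ beyond. The instability of such piecewise constant vortices is classical \cite{Flierl}. Let $\bo'$ be the sum of a narrow nonpositive bump of mass $-3$ at $r=1$ and a narrow nonnegative bump at $r=\sqrt3$, whose mass is chosen so that $\int\bo=0$. As the widths tend to zero, $\bo'\,dr\to-3\delta_1+\delta_{\sqrt3}$, and $\Omega$ converges uniformly to a function with $\Omega(1)=1$ and $\Omega(\sqrt3)=0$. We take the widths small.

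The transport part of $\LL$ generates a group of isometries of $X$, and the rest is compact by Lemma \ref{L:BS}. So $e^{t\LL}$ has essential growth bound at most zero. Thus, for each $\eps>0$, the spectrum with real part at least $\eps$ consists of finitely many eigenvalues of finite multiplicity, and on the complementary subspace $\norm{e^{t\LL}}\le C_\eps e^{\eps t}$ (see \cite[Section V.3]{EN}). To prove (i) and (ii) we must show that the only unstable eigenvalues are a simple one in the angular mode $m=2$ and its conjugate in the mode $m=-2$.

On radial functions, $\LL=0$. For $m\ge1$,
\[
\LL(ge^{im\theta})=-im\Big(\Omega g-\frac{\bo'}r\psi_g\Big)e^{im\theta},\qquad
\psi_g(r)=-\int_0^\infty k_m(r,s)g(s)s\,ds,
\]
where $k_m(r,s)=\frac1{2m}\min(r/s,s/r)^m$. An eigenvalue $-imc$ with $c\notin\R$ corresponds to a nonzero solution, regular at $0$ and decaying at infinity, of
\begin{equation}\label{e:Rayleigh}
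\psi''+\frac{\psi'}r-\frac{m^2\psi}{r^2}=g=\frac{\bo'\psi}{r(\Omega-c)}.
\end{equation}
For $m=1$ the regular solutions are the multiples of $r(\Omega-c)$, which does not decay.

For $m\ge2$ we count unstable eigenvalues with Arnold's quadratic form. The measure $d\varrho=-\bo'(\Omega-\frac13)^{-1}dr$ is nonnegative and close to $\frac92\delta_1+3\delta_{\sqrt3}$. Let $\mathcal G_m$ be the nonnegative operator on $L^2(\varrho)$ with kernel $k_m$. Every unstable generalized eigenfunction has the form $g=\bo'f/(r(\Omega-\frac13))$ with $f$ bounded. In terms of $f$, the linearized equation is
\[
\partial_tf=-im(\Omega-\tfrac13)(I-\mathcal G_m)f-\tfrac{im}3f.
\]
It conserves $((I-\mathcal G_m)f,f)_{L^2(\varrho)}$. Letting $t\to-\infty$, we see that this form vanishes on the span of the unstable generalized eigenfunctions. The dimension of that span is therefore at most the number of eigenvalues of $\mathcal G_m$ in $[1,\infty)$. For $m\ge3$, Schur's test bounds $\norm{\mathcal G_m}$ by $\sup_r\int k_3(r,\cdot)\,d\varrho$, with $r$ in the support of $\varrho$. This is close to $\frac16(\frac92+3^{-1/2})<1$, so there is no unstable eigenvalue. The trace of $\mathcal G_2$ is close to $\frac{15}8<2$, so for $m=2$ there is at most one, counted with multiplicity.

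To see that there is one, write \eqref{e:Rayleigh} for $m=2$ as
\[
\psi(r)+\int k_2(r,s)\frac{\psi(s)}{\Omega(s)-c}\,\bo'(s)\,ds=0.
\]
As the widths tend to zero, the Fredholm determinant of this equation converges, locally uniformly for $c\notin\R$, to
\[
\Big(1-\frac3{4(1-c)}\Big)\Big(1-\frac1{4c}\Big)-\frac1{48c(1-c)}
=-\frac{(4c-1)^2+\frac13}{16c(1-c)}.
\]
The limit vanishes at $c=\frac14+\frac i{4\sqrt3}$. By Hurwitz's theorem, the determinant has a zero nearby. This gives $c$, $\psi$, $g$, and $\mu=-2ic$.

For any radial $f$, the symmetry of $k_2$ gives
\[
\int\frac\psi{\Omega-c}\Big((\Omega-c)f-\frac{\bo'}r\psi_f\Big)r\,dr=\int(\psi f-g\psi_f)\,r\,dr=0.
\]
So $\psi/(\Omega-c)$ is an adjoint eigenfunction. Since $\mu$ is simple, a nonzero multiple $g^*$ of it satisfies (i), and (ii) follows.

Finally, $\Gamma_Q\cdot\nabla\bo=\re(\frac{3i}{2\pi}Q\,r\bo'e^{2i\theta})$. By \eqref{e:Rayleigh}, both $\bar c_1$ and $c_2$ are then nonzero multiples of $\int gr^3\,dr$. If this integral vanished, $\psi$ would vanish for $r\ge2$, and hence everywhere, by uniqueness for \eqref{e:Rayleigh}.
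\end{proof}

\subsection{Perturbations of the linearized equation}

We will meet several equations of the form
\begin{equation}\label{e:Lin}
\partial_t\zeta+(\bar u+b)\cdot\nabla\zeta+(K*\zeta)\cdot\nabla W=\kappa\Delta\zeta+g,
\end{equation}
where $\kappa\ge0$ and $b$ is divergence-free and locally log-Lipschitz in space. The \emph{defect} of \eqref{e:Lin} on a time interval is
\[
\kappa+\sup_{t,y}\big(\jb{y}^{-1}|b|+\jb{y}^{20}|\nabla(W-\bo)|\big).
\]
If the defect is at most $D$, a weighted energy estimate and Lemma \ref{L:BS} give
\begin{equation}\label{e:Crude}
\frac d{dt}\norm{\zeta}\le C(D)\norm{\zeta}+\norm{g}.
\end{equation}
We write $A(t)$, $B(t)$ for $A(\zeta(t))$, $B(\zeta(t))$.

\begin{prop}\label{P:Step}
Let $0<\eps\le\sigma/4$. For every sufficiently large $\tau$ there are $D_0>0$ and $C_\tau$ with the following property. Suppose that \eqref{e:Lin} has defect at most $D_0$ on $[0,\tau]$, and that
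\[
m\ge\max\Big\{A(0),\,B(0),\,C_\tau\int_0^\tau\norm{g}\Big\}.
\]
Then $B(\tau)\le e^{\eps\tau}m$. If $m=A(0)$ then also $A(\tau)\ge e^{\sigma\tau/2}A(0)$.
\end{prop}
\begin{proof}
By Lemma \ref{L:Compact} below and \eqref{e:Crude}, we can choose $D_0$ and $C_\tau$ so that
\[
\norm{\zeta(\tau)-e^{\tau\LL}\zeta(0)}\le3\norm{\zeta(0)}+C_\tau\int_0^\tau\norm g\le Cm,
\]
with $C$ independent of $\tau$. By Proposition \ref{P:Spectrum}, $B(\tau)\le(C_{\eps/2}e^{\eps\tau/2}+C)m$ and $A(\tau)\ge e^{\sigma\tau}A(0)-Cm$.
\end{proof}

\begin{lemma}\label{L:Compact}
Let $\mathcal U_j(t,s)$ be the evolution operators of a sequence of equations \eqref{e:Lin} whose defects tend to zero on $[s,t]$. Then $\mathcal U_j(t,s)\to e^{(t-s)\LL}$ strongly, and $\limsup_j\norm{\mathcal U_j(t,s)-e^{(t-s)\LL}}\le2$.
\end{lemma}
\begin{proof}
Let $\mathcal T_j$ be the evolution operators without the nonlocal term, and $\mathcal T$ the group generated by $-\bar u\cdot\nabla$. The weight in $X$ is radial, so $\norm{\mathcal T_j}\le1+o(1)$. Passing to the limit in the equation shows that $\mathcal T_j\to\mathcal T$ weakly. Since $\mathcal T$ is isometric, the convergence is strong.

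Let $\zeta_j\rightharpoonup\zeta$ in $X$. In the same way, $\mathcal U_j(r,s)\zeta_j\rightharpoonup e^{(r-s)\LL}\zeta$ for each $r$. The operators $\mathcal K_j(r)\zeta=-(K*\zeta)\cdot\nabla W_j(r)$ converge in norm to a compact operator. Hence
\[
(\mathcal U_j(t,s)-\mathcal T_j(t,s))\zeta_j=\int_s^t\mathcal T_j(t,r)\mathcal K_j(r)\,\mathcal U_j(r,s)\zeta_j\,dr
\]
converges strongly to $(e^{(t-s)\LL}-\mathcal T(t-s))\zeta$. Taking $\zeta_j=\zeta$ gives the first claim. The same argument with zero defect shows that $(e^{(t-s)\LL}-\mathcal T(t-s))\zeta_j$ has the same strong limit. Thus $(\mathcal U_j-e^{(t-s)\LL})\zeta_j=(\mathcal T_j-\mathcal T)\zeta_j+o(1)$, which gives the second.
\end{proof}

\subsection{The breakup}

A \emph{breakup} is a weak solution $\omega\not\equiv\bo$ of $\partial_t\omega+(K*\omega)\cdot\nabla\omega=0$ that lies in $L^\infty(\R\times\R^2)\cap L^\infty_{loc}(\R;X)$ and satisfies $\norm{\omega(t)-\bo}\le Ce^{\sigma t/2}$ for $t\le0$. By Yudovich's theory, it is transported by its flow and is determined by its value at any one time. (For a general theory of unstable manifolds of the Euler equations, see \cite{LZ}.)

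\begin{prop}\label{P:Breakup}
Any two breakups differ by a rotation and a translation in time. For all $q>2$ outside a countable set, every breakup satisfies
\begin{equation}\label{e:Laplace}
\int_{-\infty}^\infty e^{-\mu t/q}Q(\omega(t))\,dt\ne0.
\end{equation}
\end{prop}
\begin{proof}
Apply Proposition \ref{P:Step} with $\eps=\sigma/4$. Consider a solution of \eqref{e:Lin} on $(-\infty,t_0]$ with $g=0$, defect at most $D_0$, and norm $O(e^{\sigma t/2})$. We claim that $A(t)\ge B(t)$ for all $t\le t_0$. This inequality is preserved by a step of length $\tau$. So if it fails at $t$, it fails at every $t-j\tau$. But then $B(t)\le e^{\eps\tau j}B(t-j\tau)\to0$, a contradiction.

For a breakup, $\zeta=\omega-\bo$ solves \eqref{e:Lin} with $b=K*\zeta$ and $W=\bo$, and it never vanishes. By the claim and one further step, $A>0$ and $B\le e^{-\sigma\tau/4}A$ for all sufficiently negative $t$. Since $\tau$ can be taken as large as we wish, Proposition \ref{P:Spectrum}(iii) shows that $Q(\omega(t))\not\equiv0$.

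Given two breakups $\omega_1,\omega_2$, translate each in time so that $A(\omega_i-\bo)$ first reaches a given small value at $t=0$. Then rotate one of them so that $a(\omega_1(0))=a(\omega_2(0))$. Their difference solves \eqref{e:Lin} with $b=K*(\omega_1-\bo)$ and $W=\omega_2$. By Lemma \ref{L:Regular} below, the defect is at most $D_0$ for $t\le0$. The claim gives $\omega_1(0)=\omega_2(0)$, and so $\omega_1=\omega_2$.

Symmetrizing the Biot--Savart integral gives
\begin{equation}\label{e:Qdot}
\Big|\frac d{dt}Q(\omega)\Big|
=\frac1{2\pi}\Big|\iint\frac{y-y'}{\bar y-\bar y'}\,\omega(y)\omega(y')\,dy\,dy'\Big|
\le\frac{\norm\omega_{L^1}^2}{2\pi}.
\end{equation}
So $\int e^{-zt}Q(\omega(t))\,dt$ is holomorphic for $0<\re z<\sigma/2$, and it is not identically zero. Its zeros are countable, and they are unchanged by rotations and time translations.
\end{proof}

\begin{lemma}\label{L:Regular}
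If $\omega$ is a breakup then, for all sufficiently negative $t$, $\omega(t)$ is supported in $B_3(0)$ and $\norm{\nabla(\omega(t)-\bo)}_{L^\infty}\le Ce^{ct}$ for some $c>0$.
\end{lemma}
\begin{proof}
Call a quantity \emph{small} if it is $O(e^{ct})$ as $t\to-\infty$ for some $c>0$. Let $\zeta=\omega-\bo$, and let $\Phi_t$ be the flow of $\bar u$, whose derivatives grow polynomially in $|t|$. Then $\omega\circ\Phi_t$ is transported by the divergence-free field $v=(\nabla\Phi_t)^{-1}(K*\zeta)\circ\Phi_t$, which is small in $L^\infty$ by Lemma \ref{L:BS}. So the flow of $v$ from time $t$ back to time $s$ converges uniformly, as $s\to-\infty$, to a map $\Psi_t$ with $\Psi_t-\mathrm{id}$ small, and
\[
\zeta(t)\circ\Phi_t=\bo\circ\Psi_t-\bo.
\]
This gives the bound on the support and shows that $\zeta$ is small in $L^\infty$. Hence $v$ has small log-Lipschitz norm, and the $\Psi_t$ are locally bounded in $C^{3/4}$ for $t$ sufficiently negative. By interpolation, $\zeta$ is small in $C^{1/2}$. Then $v$ has small Lipschitz norm, so $\nabla\Psi_t-I$ is small, and therefore so is $\nabla\zeta$.
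\end{proof}

\section{A chain of vortices}\label{S:Chain}

\noindent Fix $\nu\ge0$ and $\alpha>1$. For $q\ge2$, set
\begin{gather*}
\lambda_k=q^k,\qquad \Lambda=q^{1/\alpha},\qquad d_k=\exp(\Lambda^k),\qquad x_k=(d_k,0),\\
T_k=\frac{20\log d_{k+1}}{\sigma\lambda_k}.
\end{gather*}
Thus $\lambda_k=\log^\alpha d_k$, $d_{k+1}=d_k^\Lambda$, and $T_{k+1}=(\Lambda/q)T_k$. Given integers $N\ge n_0$ and complex numbers $|p_k|\le1$, let $u$ be the global, smooth, finite energy solution to \eqref{e:NS} with initial vorticity $\sum_{k=n_0}^N\omega_k(0)$, where
\[
\omega_k(0,x_k+y)=\lambda_k\big(\bo+\re(p_k\phi)\big)(y).
\]
Its vorticity is $\sum\omega_k$, where $\partial_t\omega_k+u\cdot\nabla\omega_k=\nu\Delta\omega_k$. Each $\omega_k$ has zero integral. We write
\begin{gather*}
u_k=K*\omega_k,\qquad f_k(t,y)=(u-u_k)(t,x_k+y),\\
W_k(t,y)=\lambda_k^{-1}\omega_k(t,x_k+y),\qquad \zeta_k=W_k-e^{\nu t\Delta}\bo.
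\end{gather*}

The argument has three parts:
\begin{enumerate}
\item Whatever happens to them, the vortices remain far apart.
\item The $p_k$ can be chosen so that vortex $k$ stays almost radial until time $T_k$.
\item If we then change $p_N$ alone, by a tiny amount, every vortex $k$ begins to break up before time $T_k/2$.
\end{enumerate}

The integer $n_0$ is chosen last and is always assumed large. Unless we say otherwise, constants are independent of $n_0$, $N$, $k$, and $(p_k)$, and $o(1)$ denotes a quantity that tends to zero as $n_0\to\infty$, uniformly in the rest. We write $F\lesssim_kG$ for $F\le C\lambda_k^CG$. Note that $\lambda_k^C$ is eventually smaller than any positive power of $d_k$.

\subsection{The vortices remain apart}

\begin{prop}\label{P:Apart}
For $0\le t\le1$ and every $M$,
\begin{gather}
|u(t,x_k+y)|\le C_0(\lambda_k+|y|),\label{e:drift}\\
|\omega_k(t,x_k+y)|\lesssim_k\jb{y}^{-M},\qquad |u_k(t,x_k+y)|\lesssim_k\jb{y}^{-2},\label{e:tails}\\
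\textstyle\sum_k(|u_k|+|\omega_k|)\le C\Theta_\alpha,\label{e:sum}
\end{gather}
where $C_0$ does not depend on $q$. On any $[0,T]$, \eqref{e:tails} and \eqref{e:sum} hold with constants that depend on $T$ and $n_0$ but not on $N$.
\end{prop}
\begin{proof}
The $L^1$ and $L^\infty$ norms of $\omega_k$ do not increase, so $|u_k|+|\omega_k|\le C\lambda_k$. Fix $T$ and $n\ge n_0$, and suppose that
\begin{equation}\label{e:boot}
|u|\le C_*(\lambda_n+\Theta_\alpha)
\end{equation}
on an initial subinterval of $[0,T]$. By \eqref{e:Theta}, \eqref{e:drift} holds there for $k\ge n$. Hence $C\lambda_ke^{C_Mt}(1+|y|^2/\lambda_k^2)^{-M}$ is a supersolution that dominates $|\omega_k|$. Together with $\int\omega_k=0$, this gives \eqref{e:tails} for $k\ge n$, with constants independent of $n$.

Now consider the sum in \eqref{e:sum} at a point $x$. The terms with $k<n$ contribute at most $C\lambda_n$. At most one $k\ge n$ has $|x-x_k|\le d_k/2$, and it contributes at most $C\lambda_k\le C\Theta_\alpha(x)$. These constants are independent of $C_*$, $T$, and $q$. By \eqref{e:tails}, the other terms add up to at most $1$, provided $n\ge n(T)$. For a suitable $C_*$ we thus recover \eqref{e:boot} with $C_*/2$. By continuity, \eqref{e:boot} holds on $[0,T]$.

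For $T=1$ we take $n=n_0$. For general $T$, \eqref{e:boot} lets us apply the supersolution argument to the finitely many $k<n$ as well.
\end{proof}

Considering $|y|\le d_k/2$ and $|y|\ge d_k/2$ separately, we obtain, for $t\le1$,
\begin{equation}\label{e:fk}
|f_k|\lesssim_kd_k^{-2}\jb{y}^3,\qquad |f_k|\le d_k^{-1/2}\jb{y}.
\end{equation}
Since $e^{\nu t\Delta}\bo$ is radial, $\zeta_k$ solves \eqref{e:Lin} in the time variable $\lambda_kt$, with
\begin{equation}\label{e:zetak}
\begin{gathered}
W=e^{\nu t\Delta}\bo,\qquad b=K*(W-\bo)+K*\zeta_k+\lambda_k^{-1}f_k,\\
\kappa=\nu/\lambda_k,\qquad g=-\lambda_k^{-1}f_k\cdot\nabla W.
\end{gathered}
\end{equation}

We now fix the parameters. All the equations \eqref{e:Lin} below are considered for $t\le2T_{n_0}=o(1)$. By \eqref{e:drift}, their defects will be bounded independently of $q$. Let $C_1\ge1$ be the corresponding constant in \eqref{e:Crude}. Choose $q$ so that \eqref{e:Laplace} holds and
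\begin{equation}\label{e:q}
\Lambda\ge100,\qquad q\sigma\ge8C_1,\qquad \frac\Lambda q\le\min\Big\{\frac1{10},\frac\sigma{160C_1}\Big\}.
\end{equation}
This is possible because $\alpha>1$. Let $\eps=\sigma/(100\Lambda)$, and take $\tau$, $D_0$, $C_\tau$ from Proposition \ref{P:Step}.

\subsection{The quiet solution}

\begin{prop}\label{P:Quiet}
There are $|p_k|\le d_k^{-1}$ such that, for $n_0\le k\le N$ and $0\le t\le T_k$,
\[
\norm{\zeta_k(t)}\le d_k^{-3/2},\qquad \jb{y}^{20}|\nabla(W_k-\bo)|=o(1).
\]
\end{prop}
\begin{proof}
If $\nu=0$, take $p_k=0$, which gives a stationary solution. Assume, then, that $\nu>0$.

Given $p=(p_k)$ in the product of the disks $|p_k|\le d_k^{-1}$, form the solution $u$. For each $k$, consider the \emph{linear} equation \eqref{e:Lin} with the coefficients \eqref{e:zetak}, except that the term $K*\zeta_k$ in $b$ is multiplied by $\min\{1,d_k^{-1/2}/\norm{K*\zeta_k}_{L^\infty}\}$. We pose it on $[0,J\tau]$, where $J=\lceil\lambda_kT_k/\tau\rceil$. By \eqref{e:fk}, its defect is $o(1)$, and on each step $C_\tau\int\norm g\le\eta:=d_k^{-19/10}$.

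For the initial value $\re(p_k'\phi)$, the final value of $a$ is a real-affine function of $p_k'$. Its linear part is injective, by Proposition \ref{P:Step} with $g=0$. So exactly one $p_k'$ makes the final value of $a$ vanish. The coefficients depend continuously on $p$, and hence so does $p_k'$.

Let $A_j$, $B_j$ be the values for this solution at time $j\tau$. If $A_j\ge\max\{B_j,\eta\}$ for some $j$, Proposition \ref{P:Step} would propagate this inequality to $j=J$, where $A_J=0$. So $A_j<\max\{B_j,\eta\}$ for all $j$. Since $B_0=0$, the same proposition gives
\[
\max\{A_j,B_j\}\le e^{\eps\tau j}\eta\le Cd_k^{1/5}\eta.
\]
By \eqref{e:Crude}, the solution has norm at most $d_k^{-3/2}$ throughout. Also, $|p_k'|\le d_k^{-1}$.

By Brouwer's theorem, the map $p\mapsto p'$ has a fixed point. By Lemma \ref{L:BS}, the factor we inserted equals $1$ as long as $\norm{\zeta_k}\le2d_k^{-3/2}$. At the fixed point, $\zeta_k$ therefore agrees with the solution just estimated for as long as this holds, and hence on all of $[0,T_k]$.

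Finally, \eqref{e:drift}, \eqref{e:tails}, and Lemma \ref{L:Parabolic} give $\norm{\zeta_k}_{C^{3/2}(B_1(y))}\lesssim_k\jb{y}^{-M}$ for every $M$. Interpolating with the $L^2$ bound gives $|\nabla\zeta_k|\lesssim_kd_k^{-3/10}\jb{y}^{-20}$. Since $T_k=o(1)$, the second claim follows.
\end{proof}

\subsection{Passing the disturbance along the chain}

From now on, $u$ is the solution given by Proposition \ref{P:Quiet}. Let $\tilde u$ be the solution obtained by replacing $p_N$ with $p_N+d_{N+1}^{-4}$. Quantities belonging to $\tilde u$ carry a tilde.

\begin{prop}\label{P:Chain}
There is a $\delta>0$ such that, if $n_0$ is large, then for all $n_0\le n\le N$ there is a time $t_n\in[n/\lambda_n,T_n/2]$ for which
\begin{equation}\label{e:Hn}
\begin{gathered}
A(\tilde\zeta_n(t_n))\ge\delta/2,\\
\norm{\tilde\zeta_n(t)}\le e^{\sigma\lambda_n(t-t_n)/2}+d_n^{-1}\quad\text{for }0\le t\le t_n.
\end{gathered}
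\end{equation}
\end{prop}
\begin{proof}
We use downward induction on $n$. The number $\delta$ is fixed in Step 4, in terms of $\tau$, $D_0$, and $C_1$ only. Assume that $n<N$ and that the result holds for $n+1$; the simpler case $n=N$ is treated at the end. Write
\[
d=d_{n+1},\qquad \beta=d^{-4},\qquad s=\lambda_n(t-t_{n+1}).
\]
We work on $0\le t\le T_n$. The initial time corresponds to $s=-s_0$, where $s_0\ge n/q$. By \eqref{e:q},
\begin{equation}\label{e:s0}
e^{2C_1s_0}\le e^{C_1\lambda_nT_{n+1}}\le d^{1/8}.
\end{equation}

\medskip
\noindent\emph{Step 1: The field of the outer vortices.} Let $V=\sum_{k>n}u_k$ and $I_j=\int(x-x_{n+1})^j\omega_{n+1}\,dx$, in complex notation. By \eqref{e:tails}, $|I_j|\lesssim_{n+1}1$. We have $I_0=0$, $I_1(0)=0$, and $I_1'=\lambda_{n+1}\int f_{n+1}W_{n+1}$. So $|I_1|\lesssim_{n+1}d^{-2}$, by \eqref{e:fk}. Expanding the Biot--Savart kernel and using \eqref{e:tails}, we find that for $|x|\le d/2$,
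\[
\Big|\,\overline{V(x)}-\frac1{2\pi i}\sum_{j=1}^3\frac{I_j}{(x-x_{n+1})^{j+1}}\Big|\lesssim_{n+1}d^{-5}.
\]
Thus $|V(x_n)|\lesssim_{n+1}d^{-3}$. Setting $Q=Q(\zeta_{n+1})=I_2/\lambda_{n+1}$, Taylor's formula gives
\begin{equation}\label{e:Taylor}
|V(x)-V(x_n)-\beta\lambda_{n+1}\Gamma_Q(x-x_n)|\lesssim_{n+1}d^{-5}(d_n+|x|)^6.
\end{equation}
By \eqref{e:sum}, this holds for $|x|\ge d/2$ as well. The same is true for $\tilde V$ and $\tilde Q$.

As in \eqref{e:Qdot}, $Q$ and $\tilde Q$ are uniformly Lipschitz in $s$: the viscous term drops out because $y^2$ is harmonic, and the contribution of the other vortices is bounded by \eqref{e:fk}. By the induction hypothesis and Proposition \ref{P:Quiet}, then,
\begin{equation}\label{e:E}
|Q|+|\tilde Q|\le CE(s),\qquad
E(s)=\begin{cases}e^{q\sigma s/2}+d^{-1/2},&s\le0,\\ 1+s,&s>0.\end{cases}
\end{equation}

\medskip
\noindent\emph{Step 2: The difference of the two solutions.} The uniform part of the outer field is much larger than its strain, so we remove it by a translation. Let $h'=\tilde V(x_n)-V(x_n)$ with $h(0)=0$, so that $|h|+|h'|\lesssim_{n+1}d^{-3}$. For $k\le n$, let
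\[
\xi_k(t,y)=\tilde W_k(t,y+h(t))-W_k(t,y).
\]
Each $\xi_k$ has zero integral and vanishes initially. In the time variable $\lambda_kt$, it solves \eqref{e:Lin} with $W=W_k$, $\kappa=\nu/\lambda_k$, and
\begin{gather*}
\bar u+b=K*W_k+K*\xi_k+\lambda_k^{-1}\big(\tilde f_k(\cdot+h)-h'\big),\\
g=-\lambda_k^{-1}\Big(G(x_k+y)+\sum_{j\le n,\,j\ne k}\lambda_j(K*\xi_j)(y+x_k-x_j)\Big)\cdot\nabla W_k,
\end{gather*}
where $G(x)=\tilde V(x+h)-V(x)-h'$. By Proposition \ref{P:Quiet}, \eqref{e:fk}, and Lemma \ref{L:BS}, the defect is at most
\begin{equation}\label{e:defect}
o(1)+C\sup\norm{\xi_k}^{1/2}.
\end{equation}
By \eqref{e:Taylor} and $\Lambda\ge100$,
\[
G(x_k+y)=\beta\lambda_{n+1}\Gamma_{\tilde Q-Q}(x_k+y-x_n)+O(\beta d^{-1/2}\jb{y}^6).
\]
By Lemma \ref{L:BS},
\[
\norm{(K*\xi_j)(\cdot+x_k-x_j)\cdot\nabla W_k}\le Cd_{\max(j,k)}^{-2}\norm{\xi_j}.
\]
Set $Y=d_n^{-3/2}\sum_{k<n}\norm{\xi_k}$. The source $g_n$ in the equation for $\xi_n$ then satisfies
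\begin{equation}\label{e:gn}
\norm{g_n+\beta q\,\Gamma_{\tilde Q-Q}\cdot\nabla W_n}\le C\beta d^{-1/2}+o(1)Y.
\end{equation}
For $k<n$, $G$ contributes at most $C\beta d_nE$ to $d\norm{\xi_k}/ds$. Since $\lambda_k\le\lambda_n/q$, \eqref{e:Crude} and \eqref{e:q} give
\begin{equation}\label{e:Y}
\frac{dY}{ds}\le\frac\sigma4Y+o(1)\big(\norm{\xi_n}+\beta E\big).
\end{equation}
In the same way,
\begin{equation}\label{e:both}
\frac d{ds}(\norm{\xi_n}+Y)\le2C_1(\norm{\xi_n}+Y)+C\beta E.
\end{equation}
Integrating, with \eqref{e:s0} and $q\sigma/2\ge4C_1$, we get
\begin{equation}\label{e:upper}
\norm{\xi_n}+Y\le C\beta
\begin{cases}e^{q\sigma s/2}+d^{-3/8},&s\le0,\\ e^{2C_1s},&s>0.\end{cases}
\end{equation}

\medskip
\noindent\emph{Step 3: Vortex $n$ receives the signal.} From here on, $A$ and $B$ refer to $\xi_n$, as functions of $s$. We claim that for every sufficiently large $R$, if $n_0$ is large enough, then
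\begin{equation}\label{e:cone}
A(s)\ge\max\{B(s),\,Y(s),\,\beta e^{\sigma s/2}\}
\end{equation}
holds at $s=R$.

Take any sequence of triples $(n_0,n,N)$ satisfying the induction hypothesis, with $n_0\to\infty$. Consider $\tilde W_{n+1}(t_{n+1}+t/\lambda_{n+1})$. These functions are bounded in $L^\infty$, and they are bounded in $X$ on compact time intervals by \eqref{e:Hn} and \eqref{e:Crude}. Their viscosities tend to zero, as does, locally uniformly, the drift due to the other vortices. So a subsequence converges weakly in $X$, at each $t$, to a solution $\omega_*$ of the Euler equations. By \eqref{e:Hn},
\[
A(\omega_*(0)-\bo)\ge\delta/2,\qquad \norm{\omega_*(t)-\bo}\le e^{\sigma t/2}\quad\text{for }t\le0.
\]
Thus $\omega_*$ is a breakup. By Proposition \ref{P:Breakup}, it is obtained from one fixed breakup by a rotation and a time translation, and the last two inequalities bound the translation independently of the sequence. For each fixed $s$ we have $\tilde Q\to Q_*(qs)$, where $Q_*(t)=Q(\omega_*(t))$. Also $Q\to0$, by Proposition \ref{P:Quiet}, since $t_{n+1}\le T_{n+1}/2$.

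By \eqref{e:defect} and \eqref{e:upper}, the defect of the equation for $\xi_n$ tends to zero on compact intervals. Write $\xi_n(R)/\beta$ by Duhamel's formula. The evolution operators converge strongly, by Lemma \ref{L:Compact}, and have norms at most $e^{C_1(R-s)}$. By \eqref{e:s0}, the terms $d^{-1/2}$ and $d^{-3/8}$ in \eqref{e:E}, \eqref{e:gn}, and \eqref{e:upper} contribute $o(1)$. Dominated convergence applies to the rest, and gives
\[
\frac{\xi_n(R)}\beta\to\xi_*:=-q\int_{-\infty}^Re^{(R-s)\LL}\big(\Gamma_{Q_*(qs)}\cdot\nabla\bo\big)\,ds\quad\text{in }X.
\]
Similarly, \eqref{e:Y} gives $Y(R)/\beta\to0$. By Proposition \ref{P:Spectrum},
\[
a(\xi_*)=-c_2e^{\mu R}\int_{-\infty}^{qR}e^{-\mu t/q}Q_*(t)\,dt,\qquad B(\xi_*)\le Ce^{\sigma R/4}.
\]
By \eqref{e:Laplace}, $A(\xi_*)\ge ce^{\sigma R}$ for large $R$. The constants do not depend on the sequence. Hence, for large $R$, no such sequence can violate \eqref{e:cone} at $s=R$, which proves the claim.

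\medskip
\noindent\emph{Step 4: Vortex $n$ amplifies the signal.} Suppose that \eqref{e:cone} holds at some $s\ge R$ and that $A(s)<\delta$. Then $s\le(8/\sigma)\log d$. By \eqref{e:q}, the time corresponding to $s+\tau$ is at most
\[
\frac{T_{n+1}}2+\frac25T_n+\frac\tau{\lambda_n}\le\frac{T_n}2.
\]
On $[s,s+\tau]$, the ratio $\beta E/A(s)$ is as small as we wish if $R$ is large. So \eqref{e:both} gives
\begin{equation}\label{e:C2}
\norm{\xi_n}+Y\le C_2A(s)\quad\text{on }[s,s+\tau],
\end{equation}
with $C_2$ depending only on $\tau$ and $C_1$. By \eqref{e:gn}, $C_\tau\int_s^{s+\tau}\norm{g_n}\le A(s)$.

We fix $\delta<1$ so small that \eqref{e:defect} is at most $D_0$ when $\norm{\xi_n}\le C_2\delta$, and so that $C_2\delta e^{\sigma\tau/2}\le1/2$. Then we fix $R$, and finally $n_0$. Proposition \ref{P:Step} gives
\[
A(s+\tau)\ge e^{\sigma\tau/2}A(s)\ge B(s+\tau),
\]
and \eqref{e:Y} gives $Y(s+\tau)\le(e^{\sigma\tau/4}+o(1))A(s)$. So \eqref{e:cone} holds at $s+\tau$.

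There is therefore a first $s_*$ among $R,R+\tau,R+2\tau,\dots$ with $A(s_*)\ge\delta$. Let $t_n$ be the corresponding time. We have seen that $t_n\le T_n/2$, and \eqref{e:upper} shows that $\lambda_nt_n\ge s_*\ge n$. By \eqref{e:C2} and the growth of $A$ at each step,
\[
\norm{\xi_n(s)}\le\tfrac12e^{\sigma(s-s_*)/2}\quad\text{for }R\le s\le s_*.
\]
For $s\le R$ we have $\norm{\xi_n}\le C\beta$, by \eqref{e:upper}. Now
\[
\tilde\zeta_n=\xi_n(\cdot-h)+\big(W_n(\cdot-h)-W_n\big)+\zeta_n.
\]
The last two terms have norm at most $C|h|+d_n^{-3/2}$. Since $\phi^*$ is Lipschitz, translating $\xi_n$ by $h$ changes $a(\xi_n)$ by $O(|h|)$. This proves \eqref{e:Hn}.

For $n=N$ there are no outer vortices. Put $t_{N+1}=0$ and $V=\tilde V=h=E=0$. At $s=0$ we have $A=\beta$ and $B=Y=0$, so \eqref{e:cone} holds. Steps 2 and 4 then apply with $R=0$.
\end{proof}

\section{Non-uniqueness above the threshold}\label{S:Limit}

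\noindent It remains to let the length of the chain tend to infinity.

\begin{proof}[\textbf{Proof of Theorem \ref{T:Nonunique}}]
Fix $n_0$, and let $u^N$ and $\tilde u^N$ be the two solutions of Section \ref{S:Chain}. By \eqref{e:sum}, their velocities and vorticities are bounded by $C\Theta_\alpha$ on each $[0,T]$, uniformly in $N$. So is each derivative of their initial vorticities.

It follows that all spatial derivatives are locally bounded, uniformly in $N$. For $\nu>0$, apply Lemma \ref{L:Parabolic} and then alternate interior estimates for the div-curl system and for the vorticity equation. This bounds each derivative by a power of $\Theta_\alpha$. For $\nu=0$, the velocities are locally log-Lipschitz and their flows keep bounded sets bounded. So the vorticities are locally H\"older continuous, and the usual bootstrap applies. In both cases, \eqref{e:NS} and \eqref{e:Pi} then give local bounds on the first time derivative of the velocity and of its spatial derivatives.

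Along a subsequence, therefore, $u^N\to u$ and $\tilde u^N\to\tilde u$ locally uniformly on $[0,\infty)\times\R^2$, together with all spatial derivatives. By dominated convergence in \eqref{e:Pi}, the limits are inertial solutions, and they satisfy (i). They have the same initial velocity, because
\[
\norm{\tilde u^N(0)-u^N(0)}_{L^\infty}\le C\lambda_Nd_{N+1}^{-4}\to0.
\]

To see that they differ, let $k=n_0$ and $D=B_{d_k/2}(x_k)$. Since $\phi^*$ is bounded, Propositions \ref{P:Quiet} and \ref{P:Chain} give
\[
\norm{(\tilde\omega^N_k-\omega^N_k)(t_k)}_{L^1}\ge c\delta\lambda_k
\]
at a time $t_k\le1$ that depends on $N$. By \eqref{e:tails}, the $L^1$ norm of this component outside $D$ is $o(1)$, and so is that of all the other components inside $D$. Hence $\sup_{t\le1}\norm{\tilde\omega^N-\omega^N}_{L^1(D)}\ge1$ for all $N$, and this passes to the limit.

By \eqref{e:tails}, for $0<\gamma\le1$ the norms of $u_k^N$ and $\omega_k^N$ in $L^2(\jb{x}^{-\gamma}dx)$ are $\lesssim_kd_k^{-\gamma/2}$, which is summable in $k$. Integration by parts gives
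\[
\int|\nabla u^N|^2\jb{x}^{-\gamma}\le C\int(|u^N|^2+|\omega^N|^2)\jb{x}^{-\gamma},
\]
and (ii) follows by Fatou's lemma. The same applies to $\tilde u$.

Let $\nu>0$. Since every spatial derivative is bounded by a power of $\Theta_\alpha$, we may differentiate \eqref{e:NS} and \eqref{e:Pi} repeatedly in time. So both solutions are $C^\infty$. Lemma \ref{L:Log}, with $\rho=1$ and $\ell$ a negative power of $e\Theta_\alpha(x)$, bounds their gradients by $C\Theta_\alpha\log(e\Theta_\alpha)$. Carrying out the construction with an exponent strictly between $1$ and $\alpha$ gives (iii).
\end{proof}

\section{Afterword}\label{S:Afterword}

\noindent We close with three questions that our results do not answer.

\subsection{The endpoint}
If only the velocity is restricted, the case $\alpha=1$ remains open. The proof of Proposition \ref{P:Energy} can absorb one additional factor of $\log\log|x|$, while Proposition \ref{P:Gradient} loses that factor to the power $3/2$.

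\subsection{The Euler equations}
Theorem \ref{T:Nonunique} shows that the uniqueness up to a change of frame in \cite{K} fails for velocities and vorticities of size $\log^\alpha|x|$, $\alpha>1$. We do not claim that this exponent is sharp when $\nu=0$. Theorem \ref{T:Unique}(ii) restricts $\nabla u$, and without viscosity we have no useful bound on the velocity gradient of a vortex long after its breakup.

\subsection{Homogeneous data}
Our initial velocity is very sparse. It would be interesting to know whether non-uniqueness from infinity can occur with positive probability for a translation-invariant random initial velocity. Each fast vortex would then disturb many slower ones, and one would have to rule out cancellation among their signals.

\appendix
\section{Some lemmas}\label{A:Lemmas}

\begin{lemma}\label{L:Mild}
Let $\nu>0$, and let $u$ be an inertial solution on $[0,T]$ with $|u|\le C\Theta_\alpha$. For each $k$ there is an $M$ such that $|\nabla^ku|\le Ct^{-k/2}\Theta_\alpha^M$.
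\end{lemma}
\begin{proof}
By uniqueness of tempered solutions to the heat equation,
\[
u(t)=e^{\nu t\Delta/2}u(t/2)-\int_{t/2}^t\mathcal O_{t-s}*(u\otimes u)(s)\,ds.
\]
Here $\mathcal O_t$, the gradient of the Oseen kernel, satisfies $|\nabla^j\mathcal O_t(x)|\le C(\sqrt t+|x|)^{-3-j}$. We argue as for bounded solutions (see \cite{Gallay}), using \eqref{e:Theta} to move the weight through the convolutions. Measure $u(t)$ in H\"older norms on $B_{\sqrt t}(x)$, rescaled to the unit disk. By the formula above, a bound $C\Theta_\alpha(x)^M$ in $C^r$ for all $t\le T$ gives a bound $C\Theta_\alpha(x)^{2M}$ in $C^{r'}$ for every $r'<r+1$. We start from $r=0$ and iterate.
\end{proof}

\begin{lemma}\label{L:Parabolic}
Let $\nu>0$, and let $f$ be a smooth solution of $\partial_tf+b\cdot\nabla f=\nu\Delta f$ on $[0,T]\times B_2(x)$, where $|b|\le U$ and $U\ge1$. Then
\[
\sup_{t\le T}\norm{f(t)}_{C^{3/2}(B_1(x))}\le CU^2\big(\sup|f|+\norm{f(0)}_{C^2(B_2(x))}\big).
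\]
\end{lemma}
\begin{proof}
Rescale space by $U$ and time by $U^2$, so that the drift is bounded by $1$. Then apply the local $W^{2,1}_p$ estimates of \cite[Chapter IV]{LSU}, with $p$ large.
\end{proof}

\begin{lemma}\label{L:Log}
If $\dv u=0$ and $0<\ell\le\rho/2$ then, with all norms taken in $L^\infty(B_\rho(x))$,
\[
|\nabla u(x)|\le C\big(\rho^{-1}\norm{u}_{L^\infty}+\log(\rho/\ell)\norm{\omega}_{L^\infty}+\ell\norm{\nabla\omega}_{L^\infty}\big).
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff adapted to $B_\rho(x)$ and equal to $1$ on $B_{\rho/2}(x)$. Then $u-K*(\chi\omega)$ is harmonic in $B_{\rho/2}(x)$, so its gradient at $x$ is bounded by the first two terms. In the singular integral for $\nabla K*(\chi\omega)$, treat distances less than $\ell$ and greater than $\ell$ separately.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

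\bibitem{AKLL} D. M. Ambrose, J. P. Kelliher, M. C. Lopes Filho, and H. J. Nussenzveig Lopes, \emph{Serfati solutions to the 2D Euler equations on exterior domains}, arXiv:1401.2655.

\bibitem{Basson} A. Basson, \emph{Solutions spatialement homog\`enes adapt\'ees des \'equations de Navier--Stokes}, Ph.D. thesis, Universit\'e d'\'Evry, 2006.

\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{Cobb} D. Cobb, \emph{Bounded solutions in incompressible hydrodynamics}, arXiv:2105.03257.

\bibitem{CobbKoch} D. Cobb and H. Koch, \emph{Unbounded Yudovich solutions of the Euler equations}, arXiv:2410.05054.

\bibitem{Coic} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part I}, arXiv:2610.30655.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

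\bibitem{CK} E. Cozzi and J. P. Kelliher, \emph{Well-posedness of the 2D Euler equations when velocity grows at infinity}, arXiv:1709.07422.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{FL} P. G. Fern\'andez-Dalgo and P. G. Lemari\'e-Rieusset, \emph{Weighted energy estimates for the incompressible Navier--Stokes equations and applications to axisymmetric solutions without swirl}, J. Math. Fluid Mech. 23 (2021).

\bibitem{Flierl} G. R. Flierl, \emph{On the instability of geostrophic vortices}, J. Fluid Mech. 197 (1988), 349--388.

\bibitem{Gallay} Th. Gallay, \emph{Infinite energy solutions of the two-dimensional Navier--Stokes equations}, arXiv:1411.5156.

\bibitem{GMS} Y. Giga, S. Matsui, and O. Sawada, \emph{Global existence of two-dimensional Navier--Stokes flow with nondecaying initial velocity}, J. Math. Fluid Mech. 3 (2001), 302--315.

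\bibitem{HQSZ1} T. Y. Hou, X. Qin, P. Song, and W. Zhang, \emph{A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song, and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{Kato} J. Kato, \emph{The uniqueness of nondecaying solutions for the Navier--Stokes equations}, Arch. Ration. Mech. Anal. 169 (2003), 159--175.

\bibitem{K} J. P. Kelliher, \emph{A characterization at infinity of bounded vorticity, bounded velocity solutions to the 2D Euler equations}, arXiv:1404.3404.

\bibitem{KV} I. Kukavica and V. Vicol, \emph{On local uniqueness of weak solutions to the Navier--Stokes system with $BMO^{-1}$ initial datum}, J. Dynam. Differential Equations 20 (2008), 719--732.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

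\bibitem{LZ} Z. Lin and C. Zeng, \emph{Unstable manifolds of Euler equations}, Comm. Pure Appl. Math. 66 (2013), 1803--1836.

\bibitem{Lorenz} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus 21 (1969), 289--307.

\bibitem{MNY} C. Miao, Y. Nie, and W. Ye, \emph{Non-uniqueness of smooth solutions to the Navier--Stokes equations on torus $\mathbb T^2$}, arXiv:2602.19074.

\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

\bibitem{Serfati} Ph. Serfati, \emph{Solutions $C^\infty$ en temps, $n$-log Lipschitz born\'ees en espace et \'equation d'Euler}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 555--558.

\bibitem{Tack} S. T\"acklind, \emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique}, Nova Acta Soc. Sci. Upsal. 10 (1936), 1--57.

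\bibitem{Tych} A. Tychonoff, \emph{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}, Mat. Sb. 42 (1935), 199--216.

\bibitem{Vishik} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{VF} M. I. Vishik and A. V. Fursikov, \emph{Mathematical Problems of Statistical Hydromechanics}, Kluwer, 1988.

\end{thebibliography}

\end{document}
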